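\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\vt}{\vartheta}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\step}[2]{\smallskip\noindent\textit{\textbf{Step #1} (#2).}}
\newcommand{\pf}{\noindent\textbf{Proof:} }

\title[]{Global Regularity and Long Time Behavior of Electroconvection without Viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study two dimensional electroconvection when the only diffusion in the system is the critical Ohmic diffusion of the charge. We prove that data of any size give unique global classical solutions if the fluid obeys either the Euler equations or Darcy's law. This holds in $\R^2$, and in every smooth bounded domain with an arbitrary applied potential. The vorticity and the $C^{1,\beta}$ norm of the charge density stay bounded for all time. In $\R^2$ the bounds hold uniformly for all viscosities, and the charge density and its gradient decay at the sharp linear rates, although the velocity need not decay. Darcy's law is obtained as the limit of small inertia, uniformly in time.
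\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the electroconvection system
\be\label{eq1}
\pa_t q+u\cdot\na q+\La q=0,
\ee
\be\label{eq2}
\kappa(\pa_t u+u\cdot\na u)+\gamma u-\nu\Delta u+\na\Pi=qE,\qquad \na\cdot u=0,
\ee
\be\label{eq3}
E=-\mu Rq-\na\Phi
\ee
in a planar region $\Om$. The unknowns are the surface charge density $q$, the velocity $u$ and the pressure $\Pi$. We write $\La=(-\Delta)^{1/2}$ and $R=\na\La^{-1}$. The electric field $E$ consists of the field of the charge and of an applied field with time independent potential $\Phi$. The physical value of $\mu$ is $1$, and we also allow $\mu=0$. Two geometries are treated:
\begin{itemize}
\item $\Om=\R^2$, with $\Phi=0$ and $\nu\ge0$;
\item $\Om$ is a bounded, possibly multiply connected domain with smooth boundary, with $\Phi\in C^\infty(\overline\Om)$ and $\nu=0$. Here $\Delta$ is the Dirichlet Laplacian, and $q=0$, $u\cdot n=0$ on $\pa\Om$.
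\end{itemize}
In the \emph{inertial case} $\kappa>0$, $\gamma\ge0$, we prescribe $q(0)=q_0$ and $u(0)=u_0$. Our main interest is in $\gamma=\nu=0$, where \eqref{eq2} is the Euler equation. In the \emph{Darcy case} $\kappa=\nu=0$, $\gamma=1$, we have $u=\PP(qE)$ with $\PP$ the Leray projector, and only $q_0$ is prescribed.

The model comes from experiments on annular films held between two electrodes \cite{DDMB}. For a viscous fluid, Constantin, Elgindi, Ignatova and Vicol \cite{CEIV} proved global regularity in bounded domains. Long time dynamics and magnetic effects were studied in \cite{AI1,AI4,AGL}. Our starting point is the work of Abdo and Ignatova \cite{AI2}, who showed for $\Om=\R^2$ and $\nu=1$ that $\|q\|_{L^2}=O(t^{-1})$, $\|\na q\|_{L^2}=O(t^{-1})$ and $\|u\|_{L^2}=O(t^{-1/2})$. These results rely on viscosity. The vorticity $\omega=\na^\perp\cdot u$ obeys
\be\label{vort}
\kappa(\pa_t\omega+u\cdot\na\omega)+\gamma\omega-\nu\Delta\omega=E\cdot\na^\perp q,
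\ee
and the derivative on the right is absorbed by $\nu\Delta\omega$.

When $\nu=0$, that derivative uses up all the smoothing provided by $\La$. For a constant field $E$ one has the critical Euler--Boussinesq system, solved in $\R^2$ by Hmidi, Keraani and Rousset \cite{HKR}; Ye \cite{Y} later gave a proof which avoids their change of unknown. In electroconvection the field is not controlled by the maximum principle, because $R$ is unbounded on $L^\infty$, and so a logarithm is lost. For Darcy's law, global regularity in $\R^2$ was proved for small data in \cite{AI3}. The large data problem on the torus was solved very recently by Abdo, Constantin, Ignatova, Lin and Nguyen \cite{ACILN}, for $C^1$ data. Their proof uses finite differences and a Fourier decomposition of the law $u=-\PP(qRq)$, and hence translation invariance. Boundaries are a serious obstacle for such arguments. For critical SQG, global regularity without boundaries \cite{CaV,KNV} was extended to bounded domains only much later \cite{CIN}. We know of no earlier large data regularity result for electroconvection with the Euler equations in any geometry, nor with Darcy's law in a bounded domain.

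We prove that, in both cases and both geometries, $C^{1,\beta}$ data of any size give a unique global classical solution, and that
\[
\sup_{t\ge0}\big(\|q(t)\|_{C^{1,\beta}(\overline\Om)}+\|\omega(t)\|_{L^\infty}\big)<\infty,
\]
with a bound independent of $\nu$. These are Theorem \ref{euler} and Theorem \ref{darcy}. The choice $\mu=0$, $\Phi=-x_2$ gives global regularity in bounded domains for the critical Euler--Boussinesq system and for the critical incompressible porous medium equation. For integrable charges in $\R^2$, Theorem \ref{decay} gives the sharp rates
\[
\|q\|_{L^2}=O(t^{-1}),\qquad \|\na q\|_{L^2}=O(t^{-2}),\qquad \|\na q\|_{L^\infty}=O(t^{-3}),
\]
uniformly in $\nu\ge0$. Thus the decay of the charge found in \cite{AI2} needs neither viscosity nor decay of the velocity. Theorem \ref{limit} links the two fluid laws: as $\kappa\to0$, the charge converges to the Darcy solution at the rate $O(\kappa)$, uniformly on $[0,\infty)$.

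In the inertial case we pair the $H^1$ norm of $q$ with the $L^3$ norm of $\omega$, and we compensate for the lost logarithm by an energy of the type
\[
\|\na q\|_{L^2}^2+\frac{\|\omega\|_{L^3}^3}{\log(e+\|\omega\|_{L^3})}.
\]
The Darcy case is harder. Let $P_r=e^{r^2\Delta}$. The function $w_r=q-P_rq$ serves as a substitute for a finite difference. Since $P_r$ commutes with $\La$ in every domain, $w_r$ solves \eqref{eq1} with the single source $[P_r,u\cdot\na]q$. We show that this source, summed over all scales, is bounded \emph{pointwise} by the dissipation of $q^2$:
\[
\int_0^1\big|[P_r,u\cdot\na]q(x)\big|\frac{dr}{r\log(e/r)}\le C+C\int_{\R^2}\frac{|q(x)-q(y)|^2}{|x-y|^3}\,dy.
\]
We then apply the maximum principle to $|W|+\lambda w_r^2$, where $W$ is an average of $w_\rho$ over many scales $\rho\ll r$. Because $\int_0^1 dr/(r\log(e/r))$ diverges, $\lambda$ can be taken as small as we wish. This replaces smallness of the data, and gives a quadratic recursion for the oscillation of $q$.

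Adding a square to the quantity to be estimated is Bernstein's device; see \cite{CDV} for nonlocal versions. Absorbing the velocity by the pointwise dissipation is an idea of Constantin and Vicol \cite{CV}, used also in \cite{ACILN,Ca}. The heat semigroup was used to study $\La$ in domains in \cite{CI}. Logarithmic losses were overcome with moduli of continuity in \cite{DKSV} and \cite{ACILN}, and our weight plays the role of the logarithmic modulus in the latter work.

Section \ref{s2} collects estimates for \eqref{eq1} which do not depend on the fluid law. Sections \ref{s3} and \ref{s4} treat the inertial and the Darcy case, and section \ref{s5} the long time behavior. The Appendix contains the approximation procedure and the proof of uniqueness.

\section{Estimates for the Charge Density}\label{s2}

Fix $\beta\in(0,1)$. Let $X=H^1_0(\Om)\cap C^{1,\beta}(\overline\Om)$, and let $Y$ be the space of divergence-free fields in $H^1(\Om)\cap C^{1,\beta}(\overline\Om)$ which are tangent to $\pa\Om$. A \emph{classical solution} on $[0,T]$ is a pair
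\[
(q,u)\in L^\infty(0,T;X\times Y)\cap C([0,T];L^2)
\]
which solves \eqref{eq1}--\eqref{eq3}, the pressure being eliminated by $\PP$. Functions on $\Om$ are extended by zero to $\R^2$. Positive constants $C,c$ may depend on $\Om,\Phi,\beta,\kappa$ and on norms of the data. They do not depend on $t$, $T$, $\nu$, on the scales $r,\rho$, or on the parameter $\epsilon$ introduced below.

We first recall some standard facts. The spectral theorem gives
\be\label{sub}
\La=\frac1{\sqrt\pi}\int_0^\infty(1-P_r)\frac{dr}{r^2},\qquad R=\frac2{\sqrt\pi}\int_0^\infty\na P_r\,dr,\qquad P_r=e^{r^2\Delta}.
\ee
The kernel $H_r$ of $P_r$ satisfies $0\le H_r(x,y)\le\Gamma_r(x-y)$, where $\Gamma_r(z)=(4\pi r^2)^{-1}e^{-|z|^2/(4r^2)}$, and
\be\label{gauss}
|\na_x^i\na_y^jH_r(x,y)|\le Cr^{-i-j}k_r(x-y),\qquad k_r(z)=r^{-2}e^{-c|z|^2/r^2},
\ee
for $0\le i,j\le2$ and $r>0$. For $j=0$ and $r\le1$ see \cite[Ch.~IV, \S16]{LSU}. The other cases follow from symmetry, the semigroup property and, in bounded domains, exponential decay. The constant $c$ in $k_r$ may decrease from line to line.

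Let $[\,\cdot\,]_\alpha$ be the $C^\alpha$ seminorm. For $f\in X$ and $0<\alpha\le\beta$, the semigroup characterization of H\"older spaces \cite[\S3.1]{L} reads
\be\label{hold}
[\na f]_\alpha\simeq\sup_{r>0}r^{-1-\alpha}\|f-P_rf\|_{L^\infty}\simeq\sup_{r>0}r^{1-\alpha}\|\na^2P_rf\|_{L^\infty}.
\ee
In particular the operators $P_r$ are uniformly bounded for this seminorm. We use the interpolation inequalities \cite{BM}
\be\label{int1}
\|\na f\|_{L^\infty}\le C\|f\|_{L^\infty}^{\frac\alpha{1+\alpha}}[\na f]_\alpha^{\frac1{1+\alpha}},
\ee
\be\label{int2}
\|\na f\|_{L^3}^3\le C\|f\|_{L^\infty}\|\La^{\frac32}f\|_{L^2}^2.
\ee
No lower order terms are needed in \eqref{hold}--\eqref{int2}. In $\R^2$ this follows by scaling. In bounded domains it follows from $\|f\|_{C^{1,\alpha}}\le C[\na f]_\alpha$, $\|f\|_{L^\infty}\le C\|f-P_1f\|_{L^\infty}$ and $\|f\|_{H^{3/2}}\le C\|\La^{3/2}f\|_{L^2}$.

By \eqref{hold} and \eqref{int1}, $\|\na(f-P_rf)\|_{L^\infty}\le Cr^\beta[\na f]_\beta$. Inserting this, \eqref{gauss} and \eqref{hold} in \eqref{sub} gives
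\be\label{RX}
\|Rf\|_{W^{1,\infty}}+\|\La f\|_{C^\beta}\le C\|f\|_X.
\ee
The operator $R$ is an isometry in $L^2$. By \eqref{sub} and \eqref{gauss}, its kernel is $O(|x-y|^{-2})$ with gradient $O(|x-y|^{-3})$. Hence $R^*$ is of weak type $(1,1)$ \cite[Ch.~III]{CW}, and interpolation and duality give
\be\label{Rp}
\|Rf\|_{L^p}\le Cp\|f\|_{L^p},\qquad 2\le p<\infty.
\ee
Finally, divergence-free fields tangent to $\pa\Om$ satisfy, for $2\le p<\infty$, the elliptic estimates
\be\label{ell}
\|\na u\|_{L^p}\le C_p(\|u\|_{L^2}+\|\omega\|_{L^p}),\qquad \|u\|_Y\le C(\|u\|_{L^2}+\|\omega\|_{L^2}+\|\omega\|_{C^\beta}).
\ee

\begin{lem}\label{lgrad}
For $f\in L^\infty(\Om)$, $a\in\R$, $r>0$ and $y\in\Om$,
\[
|\na P_rf(y)|\le\frac Cr\int_{\R^2}k_r(y-z)|f(z)-a|\,dz.
\]
In particular, $\|\na P_rf\|_{L^\infty}\le C\min\{\|\na f\|_{L^\infty},\,r^{-2/3}\|\na f\|_{L^3}\}$ for $f\in X$.
\end{lem}

\pf In $\Om$ we have $P_rf=P_r(f-a)+aP_r1$, and \eqref{gauss} controls the first term. The second matters only if $\Om$ is bounded. Let $d$ be the distance from $y$ to $\pa\Om$. We claim that $|\na P_r1(y)|\le Cr^{-1}e^{-cd^2/r^2}$. If $d\le r$ this follows from \eqref{gauss}. If $d>r$, take a cutoff $\chi\in C_c^\infty(B(y,d))$ equal to $1$ on $B(y,d/2)$, with $|\Delta\chi|\le Cd^{-2}$, and apply \eqref{gauss} to
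\[
P_r1=P_r(1-\chi)+\chi+\int_0^r2\rho\,P_\rho\Delta\chi\,d\rho.
\]
The claim follows, because $1-\chi$ and $\Delta\chi$ vanish on $B(y,d/2)$. A disc of radius $r$ centered on $\pa\Om$ meets $\Om^c$ in a set of area at least $cr^2$. Therefore $e^{-cd^2/r^2}\le C\int_{\Om^c}k_r(y-z)\,dz$. Since $|f-a|=|a|$ on $\Om^c$, the first assertion is proved. For the second take $a=f(y)$ and use the Lipschitz or the Morrey inequality in $\R^2$. \qed

\begin{lem}\label{lcom}
Let $V\in W^{1,\infty}(\Om)$ be divergence-free and tangent to $\pa\Om$, and let $f\in X$. Then
\be\label{com}
[P_r,V\cdot\na]f=\int_0^{r^2}e^{(r^2-s)\Delta}\,\na\cdot\big((\na V+\na V^T)\na e^{s\Delta}f\big)\,ds.
\ee
Consequently, for $2<p<\infty$,
\be\label{comp}
\|[P_r,V\cdot\na]f\|_{L^\infty}\le C_p\,r^{1-\frac2p}\|\na V\|_{L^p}\|\na f\|_{L^\infty}.
\ee
\end{lem}

\pf The function $f_s=e^{s\Delta}f$ is smooth and vanishes on $\pa\Om$, so $V\cdot\na f_s\in H^1_0$. Thus
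\[
-\frac d{ds}\,e^{(r^2-s)\Delta}(V\cdot\na f_s)=e^{(r^2-s)\Delta}\big(\Delta(V\cdot\na f_s)-V\cdot\na\Delta f_s\big).
\]
As $\na\cdot V=0$, the last bracket equals $\na\cdot((\na V+\na V^T)\na f_s)$ in $H^{-1}$. Integration in $s$ gives \eqref{com}. By \eqref{gauss}, the norm of $e^{s\Delta}\na\cdot$ from $L^p$ to $L^\infty$ is at most $Cs^{-1/2-1/p}$. With Lemma \ref{lgrad} this gives \eqref{comp}. \qed

\medskip
All a priori estimates are carried out on \emph{regularized solutions}, in which \eqref{eq1} is replaced by
\be\label{reg}
\cL q=0,\qquad \cL=\pa_t+u\cdot\na+\La-\epsilon\Delta,\qquad 0<\epsilon\le1.
\ee
They are constructed in the Appendix. On an interval of existence $[0,T]$ they have the regularity of classical solutions. In addition $q\in L^2(0,T;H^2)\cap H^1(0,T;L^2)$, and $\pa_tq$, $\na^2q$ are continuous in $\Om\times(0,T]$. The function $q$ is continuous, vanishes on $\pa\Om$, and tends to zero at infinity uniformly on $[0,T]$. The same properties hold for $w_r=q-P_rq$. Hence the positive maxima used below are attained, at points $x\in\Om$. We have
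\be\label{weq}
\cL w_r=\cC_r,\qquad \cC_r=[P_r,u\cdot\na]q,
\ee
and, since $w_r=-\int_0^{r^2}\Delta e^{s\Delta}q\,ds$,
\be\label{Pw}
\|P_\rho w_r\|_{L^\infty}\le r^2\|\Delta P_\rho q\|_{L^\infty}\le Cr^2\rho^{-2}\|q\|_{L^\infty}.
\ee
Multiplying \eqref{reg} by $-\Delta q$, and using $u\cdot\na q\in H_0^1$ to integrate by parts, we get
\be\label{H1}
\frac12\frac d{dt}\|\na q\|_{L^2}^2+\|\La^{\frac32}q\|_{L^2}^2\le\int_\Om|\na u||\na q|^2dx.
\ee
If $f\in X$ and $f(x)=\|f\|_{L^\infty}$, then the integrand for $\La f(x)$ in \eqref{sub} is nonnegative. Keeping only the scales larger than $\rho$ gives
\be\label{low}
\La f(x)\ge\frac1{2\rho}\big(\|f\|_{L^\infty}-\|P_\rho f\|_{L^\infty}\big)\qquad\text{for all }\rho>0.
\ee
The next lemma is essentially due to C\'ordoba and C\'ordoba \cite{CC}.

\begin{lem}\label{ldec}
For a regularized solution the norms $\|q(t)\|_{L^p}$, $1\le p\le\infty$, do not increase, and $2\int_0^T\|\La^{1/2}q\|_{L^2}^2dt\le\|q_0\|_{L^2}^2$. The function $m(t)=\|q(t)\|_{L^\infty}$ is at most $Ce^{-ct}$ if $\Om$ is bounded. In $\R^2$ it is at most $C(1+t)^{-1}$, and at most $C(1+t)^{-2}$ if $q_0\in L^1$.
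\end{lem}

\pf Let $\varphi\ge0$ be smooth and convex with $\varphi(0)=0$. By convexity and Jensen's inequality, $\int\varphi'(q)(q-P_rq)\ge\int(\varphi(q)-\varphi(P_rq))\ge0$. So $\int\varphi(q)$ does not increase, which gives the first assertion by approximation. The second is the $L^2$ energy inequality.

Let $p\in\{1,2\}$, and let $(x,t)$ be a positive maximum of $(t-t_0)^{2/p}|q|$ on $\overline\Om\times[t_0,T]$, say with $q(x,t)>0$. With $\tau=t-t_0$, the equation gives $\La q(x,t)\le2m(t)/\tau$. By \eqref{low} with $\rho=\tau/8$, we get $m(t)\le2\|P_\rho q(t)\|_{L^\infty}\le C\tau^{-2/p}\|q(t_0)\|_{L^p}$. Thus $(t-t_0)^{2/p}m(t)\le C\|q(t_0)\|_{L^p}$ on all of $[t_0,T]$. In $\R^2$ take $t_0=0$. In a bounded domain take $p=2$, $t_0=t/2$, and use the exponential decay of $\|q\|_{L^2}$, which follows from the Poincar\'e inequality. \qed

\medskip
For a positive $C^1$ weight $\vt(t)$ we set $\|f\|_\vt=\sup_{0\le t\le T}\vt(t)\|f(t)\|_{L^\infty}$.

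\begin{lem}\label{lw}
Let $r,\rho>0$ and $\vt'\le\vt/(4\rho)$. A regularized solution satisfies
\[
\|w_r\|_\vt\le\vt(0)\|w_r(0)\|_{L^\infty}+2\|P_\rho w_r\|_\vt+4\rho\|\cC_r\|_\vt.
\]
\end{lem}

\pf Suppose that $\vt|w_r|$ has its maximum at $(x,t)$ with $t>0$, say with $w_r(x,t)>0$. There $0\le\vt'w_r+\vt(\cC_r-\La w_r)$. By \eqref{low},
\[
\frac1{2\rho}\big(w_r-\|P_\rho w_r\|_{L^\infty}\big)\le\frac{w_r}{4\rho}+|\cC_r|
\]
at that point, and we multiply by $4\rho\vt$. \qed

\begin{lem}\label{lsch}
Let $0<\alpha\le\beta$ and $2/(1-\alpha)\le p<\infty$. There is $c_0>0$ such that, if $\vt'\le c_0\vt$, then a regularized solution satisfies
\[
\sup_{t\le T}\vt(t)[\na q(t)]_\alpha\le C\vt(0)[\na q_0]_\alpha+C\Big(1+\sup_{t\le T}\|\na u(t)\|_{L^p}\Big)\|\na q\|_\vt.
\]
\end{lem}

\pf By \eqref{hold}, the number $N=\sup_{r>0}r^{-1-\alpha}\|w_r\|_\vt$ is finite and comparable to the left side. For $r\ge1$ we use $\|w_r\|_\vt\le Cr\|\na q\|_\vt$, a consequence of $w_r=-\int_0^{r^2}e^{s\Delta}\na\cdot\na q\,ds$ and \eqref{gauss}. For $r\le1$ and $\rho=Kr$, \eqref{Pw} and \eqref{hold} give
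\[
2\|P_\rho w_r\|_\vt\le CK^{\alpha-1}r^{1+\alpha}N\le\tfrac12r^{1+\alpha}N,
\]
once $K$ is fixed large enough. By \eqref{comp}, $\rho\|\cC_r\|_\vt\le Cr^{1+\alpha}\sup_t\|\na u\|_{L^p}\|\na q\|_\vt$. We set $c_0=1/(4K)$, apply Lemma \ref{lw}, and absorb $N/2$. \qed

\section{Global Regularity for the Euler Model}\label{s3}

\begin{thm}\label{euler}
Let $\kappa>0$ and $\gamma\ge0$. Let $\Om=\R^2$ and $\nu\ge0$, or let $\Om$ be bounded and $\nu=0$. For every $q_0\in X$ and $u_0\in Y$, the system \eqref{eq1}--\eqref{eq3} has a unique global classical solution. It obeys
\be\label{eb}
\|q(t)\|_X+\|u(t)\|_{H^1}+\|u(t)\|_{L^\infty}+\|\omega(t)\|_{L^\infty}\le C,\qquad \|u(t)\|_Y\le\exp(Ce^{Ct})
\ee
for all $t\ge0$, with $C$ independent of $\nu$. In $\R^2$, the solutions converge as $\nu\to0$ to the inviscid solution in $C([0,T];L^2)$ for every $T$, at the rate $O(\sqrt\nu)$.
\end{thm}

\pf By the Appendix, it is enough to prove \eqref{eb} for regularized solutions. Put $g(t)=\|\na q(t)\|_{L^3}$. Let $\theta(t)=1$ if $\Om$ is bounded, and $\theta(t)=(1+t)^{-1}\log(e+t)$ if $\Om=\R^2$.

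\step{1}{Energy and vorticity}
In $\R^2$ we have $\|qE\|_{L^2}\le C\|q\|_{L^4}^2\le C\|\La^{1/2}q\|_{L^2}^2$. In a bounded domain we have $\|qE\|_{L^2}\le Cm$. By Lemma \ref{ldec} and the energy inequality for \eqref{eq2},
\be\label{energy}
\|u(t)\|_{L^2}\le\|u_0\|_{L^2}+\kappa^{-1}\int_0^t\|qE\|_{L^2}ds\le C.
\ee
Equation \eqref{vort} gives
\be\label{vp}
\|\omega(t)\|_{L^p}\le\|\omega_0\|_{L^p}+\kappa^{-1}\int_0^t\|E\|_{L^\infty}\|\na q\|_{L^p}ds,\qquad 2\le p\le\infty.
\ee
Let $z(t)$ be $e$ plus the right side of \eqref{vp} for $p=3$. Then $\|\na u\|_{L^3}\le Cz$ by \eqref{ell}.

\step{2}{A logarithmic bound for the field}
By Lemma \ref{lgrad} and \eqref{gauss},
\[
\|\na P_rq\|_{L^\infty}\le C\min\{r^{-2/3}g,\ r^{-1}m,\ r^{-2}\|q\|_{L^2}\}.
\]
For $0<\delta\le1\le L$, \eqref{sub} then gives $\|Rq\|_{L^\infty}\le C(\delta^{1/3}g+m\log(L/\delta)+L^{-1})$. Take $L=1$ in a bounded domain, $L=1+t$ in $\R^2$, and $\delta=(Lz)^{-3}$. We obtain
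\be\label{Elog}
\|E\|_{L^\infty}\le C\theta\Big(\log z+\frac gz\Big).
\ee

\step{3}{The modified energy}
Since $z'=\kappa^{-1}\|E\|_{L^\infty}g\ge0$ and $\log z\ge1$, \eqref{Elog} implies
\[
\frac d{dt}\frac{z^3}{\log z}\le\frac{3z^2z'}{\log z}\le C\theta(z^2g+zg^2).
\]
The right side of \eqref{H1} is at most $Czg^2$. By \eqref{int2}, $g^3\le Cm\|\La^{3/2}q\|_{L^2}^2$. So Young's inequality shows that $\mathcal E=\|\na q\|_{L^2}^2+z^3/\log z$ satisfies
\[
\mathcal E'+2\|\La^{\frac32}q\|_{L^2}^2\le Czg^2+C\theta z^2g\le\|\La^{\frac32}q\|_{L^2}^2+C\big(m^2+\theta^{\frac32}m^{\frac12}\big)z^3.
\]
Now $z\le\mathcal E$, so that $z^3\le\mathcal E\log\mathcal E$. By Lemma \ref{ldec}, the time integral of $m^2+\theta^{3/2}m^{1/2}$ is at most $C$ in both geometries. Hence $\log\log\mathcal E\le C$, and
\be\label{mod}
z(t)+\|\na q(t)\|_{L^2}+\int_0^t\|\La^{\frac32}q\|_{L^2}^2ds\le C.
\ee

\step{4}{Bounded vorticity}
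We apply Lemma \ref{lsch} with $\vt=1$, $p=3$ and $\alpha=\min\{\beta,1/3\}$. By \eqref{int1}, $N=\sup_t[\na q]_\alpha$ obeys $N\le C+CN^{1/(1+\alpha)}$. Thus $N\le C$ and
\[
\|\na q\|_{L^\infty}\le Cm^{\frac\alpha{1+\alpha}}.
\]
With \eqref{mod} this gives $g\le C$, and so $\|E\|_{L^\infty}\le C\theta$ by \eqref{Elog}. The time integral of $\theta m^{\alpha/(1+\alpha)}$ is bounded, and \eqref{vp} yields $\|\omega\|_{L^\infty}\le C$.

We also have $\|\omega\|_{L^2}\le C$. This is immediate in a bounded domain. In $\R^2$ it follows from \eqref{vp}, because $\theta$ is square integrable and $\|\na q\|_{L^2}^2\le\|\La^{1/2}q\|_{L^2}\|\La^{3/2}q\|_{L^2}$ has bounded time integral. By \eqref{ell}, $\|\na u\|_{L^p}\le C_p$ for $2\le p<\infty$, and therefore $\|u\|_{L^\infty}\le C$. A second use of Lemma \ref{lsch}, with $\alpha=\beta$, gives $\|q\|_X\le C$.

\step{5}{H\"older norm of the vorticity}
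By \eqref{RX}, the right side of \eqref{vort} is now bounded in $C^\beta$. The standard H\"older estimate for transport-diffusion equations, which is uniform in $\nu$, and the logarithmic bound for the velocity gradient (see \cite{BCD,K,MB}) give
\[
\|\omega(t)\|_{C^\beta}\le C(1+t)\exp\Big(C\int_0^t\|\na u\|_{L^\infty}ds\Big),\qquad \|\na u\|_{L^\infty}\le C\log(e+\|\omega\|_{C^\beta}).
\]
Gronwall's inequality and \eqref{ell} give the second bound in \eqref{eb}. \qed

\section{Global Regularity for the Darcy Model}\label{s4}

\begin{thm}\label{darcy}
Let $\kappa=\nu=0$ and $\gamma=1$, and let $\Om$ be $\R^2$ or a smooth bounded domain. For every $q_0\in X$, the system \eqref{eq1}--\eqref{eq3} has a unique global classical solution, and
\be\label{db}
\sup_{t\ge0}\big(\|q(t)\|_X+\|u(t)\|_Y\big)\le C.
\ee
\end{thm}

The proof rests on two propositions. We put $\ell(r)=1+\log_+(1/r)$. For $f\in X$, extended by zero, we put
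\be\label{D}
D[f](x)=\frac1{2\pi}\int_{\R^2}\frac{|f(x)-f(y)|^2}{|x-y|^3}dy=\frac1{\sqrt\pi}\int_0^\infty\!\!\int_{\R^2}\Gamma_\rho(x-y)|f(x)-f(y)|^2dy\,\frac{d\rho}{\rho^2}.
\ee
We stress that this is the dissipation of the whole plane, even when $\Om$ is bounded.

\begin{prop}\label{pcom}
Let $q\in X$ with $\|q\|_{L^2}+\|q\|_{L^\infty}\le M$, let $u=\PP(qE)$, and let $\cC_r=[P_r,u\cdot\na]q$. There is $C_0$, depending only on $M$, $\Om$ and $\Phi$, such that for every $x\in\Om$
\be\label{c1}
\int_0^1|\cC_r(x)|\frac{dr}{r\ell(r)}\le C_0\big(1+D[q](x)\big),
\ee
\be\label{c2}
|\cC_r(x)|\le C_0\,r^{-\frac12}\ell(r)\big(1+D[q](x)\big)^{\frac12},\qquad 0<r\le1.
\ee
\end{prop}

\pf Fix $x$. Let $h=q-q(x)$ on $\R^2$, and let $G=hE$ in $\Om$, $G=0$ outside. As $E$ is a gradient, $\omega=\na^\perp\cdot G$ in $\Om$.

\step{1}{Local norms}
For a function $f$ on $\R^2$ define
\[
\langle f\rangle_\rho^2=\rho^{-2}\int_{\R^2}e^{-|y-x|/\rho}|f(y)|^2dy.
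\]
A translation by $z$ changes this norm by a factor of at most $e^{|z|/(2\rho)}$. The inequalities of Cauchy--Schwarz and Minkowski give, respectively,
\be\label{loc}
(k_\rho*|f|)(y)\le Ce^{|y-x|/(2\rho)}\langle f\rangle_\rho,\qquad \langle k_\rho*|f|\rangle_\rho\le C\langle f\rangle_\rho.
\ee
By Fubini's theorem, $\int_0^\infty\langle h\rangle_\rho^2\rho^{-2}d\rho=4\pi D[q](x)$. Hence
\be\label{aL2}
\int_0^\infty a(\rho)^2\frac{d\rho}\rho\le C\big(1+D[q](x)\big),\qquad a(\rho):=\rho^{-\frac12}\langle h\rangle_\rho+\min\{\rho,\rho^{-1}\}^{\frac12}.
\ee
By \eqref{Rp}, $\|E\|_{L^p}\le C_1p$ for all $p\ge2$. With $p=6\ell(\rho)$ we get
\[
\int_{\{|E|>eC_1p\}}|E|^2dy\le(eC_1p)^{2-p}(C_1p)^p=(eC_1p)^2e^{-p}\le C\min\{\rho,1\}^4.
\]
On this exceptional set we use $|h|\le2M$, and elsewhere $|G|\le eC_1p|h|$. Therefore
\be\label{Ga}
\langle G\rangle_\rho\le C\ell(\rho)\langle h\rangle_\rho+C\min\{\rho,\rho^{-1}\}\le C\ell(\rho)\rho^{\frac12}a(\rho).
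\ee

\step{2}{Splitting of the velocity}
We have $u=u_H+\na^\perp\Delta^{-1}\na^\perp\cdot G$, where $u_H$ is divergence-free, curl-free and tangent to $\pa\Om$. In $\R^2$, $u_H=0$. In a bounded domain such fields are smooth and form a finite dimensional space, so $\|u_H\|_{C^1}\le C\|u\|_{L^2}\le C$. For $0<r\le1$ write $u=v+V$, where
\[
v=-\int_0^r2\rho\,\na^\perp P_\rho\na^\perp\cdot G\,d\rho,\qquad V=u_H-\int_r^\infty2\rho\,\na^\perp P_\rho\na^\perp\cdot G\,d\rho.
\]
Both fields are divergence-free and tangent to $\pa\Om$, and $V\in W^{1,\infty}$. Set
\[
B=r+\int_0^\infty\min\Big\{1,\frac r\rho\Big\}\langle G\rangle_\rho\frac{d\rho}\rho.
\]
We claim that
\be\label{split}
|v(x)|+\langle v\rangle_r\le CB,\qquad |\na V(y)|\le Cr^{-1}Be^{|y-x|/(2r)}\quad(y\in\Om).
\ee
Since $H_\rho$ vanishes on $\pa\Om$, the derivative on $G$ can be moved to the kernel. So \eqref{gauss} gives $|\na^jP_\rho\na^\perp\cdot G|\le C\rho^{-j-1}k_\rho*|G|$ for $j=1,2$. With \eqref{loc}, this proves the bounds on $v(x)$ and $\na V$.

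To bound $\langle v\rangle_r$, note that $v=\mathcal TG$ with $\mathcal T=-(\na^\perp\La^{-1})(1-P_r)(\La^{-1}\na^\perp\cdot)$. This operator has norm at most $1$ in $L^2(\Om)$. For $|y-z|\ge r$ its kernel is bounded by
\[
C\int_0^rk_\rho(y-z)\frac{d\rho}\rho\le Ck_r(y-z).
\]
Tile $\R^2$ by squares $Q$ of side $r$, and let $3Q$ be the concentric square of side $3r$. Splitting $G$ into its parts inside and outside $3Q$, we get
\[
\|v\|_{L^2(Q)}\le\|G\|_{L^2(3Q)}+C\|k_r*|G|\|_{L^2(Q)}.
\]
The weight $e^{-|y-x|/r}$ is comparable to a constant on each $3Q$. We square, multiply by the weight and sum over $Q$. By \eqref{loc}, $\langle v\rangle_r\le C\langle G\rangle_r$. Finally $\langle G\rangle_r\le2\langle G\rangle_\rho$ for $r\le\rho\le2r$, so $\langle G\rangle_r\le CB$. This proves \eqref{split}.

\step{3}{The commutator at one scale}
Since $v\cdot\na q=\na\cdot(vh)$ in $\Om$,
\[
[P_r,v\cdot\na]q(x)=-\int_\Om\na_yH_r(x,y)\cdot v(y)h(y)\,dy-v(x)\cdot\na P_rq(x).
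\]
We use \eqref{gauss} and Cauchy--Schwarz in the first term, and Lemma \ref{lgrad} with the constant $q(x)$ in the second. The result is at most $Cr^{-1}(\langle v\rangle_r+|v(x)|)\langle h\rangle_r$ in absolute value.

For $V$ we use \eqref{com}. Put $\rho_1=\sqrt{r^2-s}$ and $\rho_2=\sqrt s$. By \eqref{gauss}, \eqref{split} and Lemma \ref{lgrad}, again with the constant $q(x)$, the integrand of \eqref{com} at $x$ is bounded by
\[
\frac{CB}{r\rho_1\rho_2}\int_{\R^2}k_{\rho_1}(x-y)e^{|y-x|/(2r)}(k_{\rho_2}*|h|)(y)\,dy\le\frac{CB}{r\rho_1\rho_2}(k_r*|h|)(x).
\]
Here the exponential was absorbed in the Gaussian, as $\rho_1\le r$, and we used $k_{\rho_1}*k_{\rho_2}\le Ck_r$. Since $\int_0^{r^2}(\rho_1\rho_2)^{-1}ds=\pi$, we conclude from \eqref{loc} and \eqref{split} that
\be\label{one}
|\cC_r(x)|\le Cr^{-1}B\,\langle h\rangle_r.
\ee

\step{4}{Summation over scales}
Let
\[
a^*(r)=\int_0^\infty\min\Big\{\frac\rho r,\frac r\rho\Big\}^{\frac14}a(\rho)\frac{d\rho}\rho.
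\]
We have $\min\{1,r/\rho\}\rho^{1/2}=r^{1/2}\min\{\rho/r,r/\rho\}^{1/2}$ and $\ell(\rho)\le\ell(r)\ell(\rho/r)$. Also $r^{1/2}\le Ca^*(r)$ for $r\le1$. So \eqref{Ga} gives $B\le Cr^{1/2}\ell(r)a^*(r)$, and \eqref{one} becomes
\[
|\cC_r(x)|\le C\ell(r)\,r^{-\frac12}\langle h\rangle_r\,a^*(r)\le C\ell(r)\,a(r)\,a^*(r).
\]
By Young's convolution inequality on the multiplicative group $(0,\infty)$, the norms of $a^*$ in $L^2(dr/r)$ and in $L^\infty$ are at most $C\|a\|_{L^2(dr/r)}$. Now \eqref{c1} follows from Cauchy--Schwarz and \eqref{aL2}. The bound \eqref{c2} follows from $\langle h\rangle_r\le CM$ and \eqref{aL2}. \qed

\medskip
We may assume $q_0\ne0$. For a regularized solution in the Darcy case define
\[
b(r)=\sup_{0\le t\le T}\ \sup_{0<\rho\le r}\|w_\rho(t)\|_{L^\infty}\le2\|q_0\|_{L^\infty}.
\]

\begin{prop}\label{prec}
There are $A\ge2$ and $C$, independent of $T$ and $\epsilon$, such that
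\be\label{rec}
b(r^A)\le\frac{b(r)^2}{8\|q_0\|_{L^\infty}}+Cr,\qquad 0<r\le e^{-1}.
\ee
\end{prop}

\pf By Lemma \ref{ldec}, Proposition \ref{pcom} holds at all times with the same $C_0$. Let
\[
\lambda=\frac1{16\|q_0\|_{L^\infty}},\qquad K=\frac{16C_0}\lambda,\qquad A=8e^K.
\]
Define $r_*<r^3$ by $\ell(r_*)=e^K\ell(r^3)$. Then $r^A\le r_*^2$, and $d\rho/(K\rho\ell(\rho))$ is a probability measure on $[r_*,r^3]$. Put
\[
w=w_r,\qquad W=\frac1K\int_{r_*}^{r^3}w_\rho\frac{d\rho}{\rho\ell(\rho)},\qquad \overline Z=\max_{\overline\Om\times[0,T]}\big(|W|+\lambda w^2\big).
\]
We shall prove that
\be\label{Zb}
\overline Z\le\lambda b(r)^2+Cr.
\ee
If the maximum is attained at $t=0$, this holds because $|W(0)|\le Cr$ by \eqref{hold}. So we assume that $\overline Z>0$ is attained at $(x,t)$ with $x\in\Om$ and $t>0$. Choose $\sigma=\pm1$ with $\sigma W(x,t)=|W(x,t)|$. Then $Z=\sigma W+\lambda w^2$ also attains its maximum $\overline Z$ at $(x,t)$. In the next two steps the time $t$ is fixed, and we estimate
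\[
I=\sigma\La W(x)+2\lambda w(x)\La w(x).
\]

\step{1}{Upper bound for $I$}
At the maximum, $(\pa_t+u\cdot\na-\epsilon\Delta)Z\ge0$. Since $-\Delta(w^2)\le-2w\Delta w$, this gives $I\le|\cL W|+2\lambda|w||\cL w|$ at $x$. By \eqref{weq}, \eqref{c1} and the choice of $K$,
\[
|\cL W|\le\frac\lambda{16}(1+D[q]).
\]
By \eqref{c2} and Young's inequality,
\[
2\lambda|w||\cL w|\le\frac\lambda{16}(1+D[q])+Cr^{-1}\ell(r)^2.
\]
The extension of $P_rq$ by zero is bounded by $C$ and has Lipschitz constant at most $C/r$. Hence $D[q]\le2D[w]+2D[P_rq]\le2D[w]+C/r$, and
\be\label{Iup}
I\le\frac\lambda4D[w](x)+Cr^{-\frac32}.
\ee

\step{2}{Two lower bounds for $I$}
By \eqref{sub}, $I=\pi^{-1/2}\int_0^\infty I_\rho\,\rho^{-2}d\rho$, where $I_\rho$ is the value of $\sigma(W-P_\rho W)+2\lambda w(w-P_\rho w)$ at $x$. Expanding the square, we check that
\be\label{Irho}
I_\rho=\int_\Om H_\rho(x,y)\Big(\overline Z-Z(y)+\lambda|w(x)-w(y)|^2\Big)dy+\big(1-P_\rho1(x)\big)\big(\overline Z+\lambda w(x)^2\big).
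\ee
The last term makes up for the degeneracy of $H_\rho$ near the boundary. Indeed, $1-P_\rho1(x)$ is the integral over $\R^2$ of the nonnegative function $\Gamma_\rho(x-y)-H_\rho(x,y)$. By the definition of $\overline Z$, for every $y\in\R^2$,
\[
\overline Z+\lambda w(x)^2\ge\lambda\big(w(y)^2+w(x)^2\big)\ge\frac\lambda2|w(x)-w(y)|^2.
\]
Since also $Z(y)\le\overline Z$, we obtain
\[
I_\rho\ge\frac\lambda2\int_{\R^2}\Gamma_\rho(x-y)|w(x)-w(y)|^2dy\ge0.
\]
By \eqref{D}, $I\ge\frac\lambda2D[w](x)$. Together with \eqref{Iup} this gives $I\le Cr^{-3/2}$.

On the other hand, \eqref{Irho} shows that
\[
I_\rho\ge\overline Z-P_\rho Z(x)\ge\overline Z-\lambda b(r)^2-\|P_\rho W\|_{L^\infty}.
\]
For $\rho\ge r^{5/2}$, \eqref{Pw} gives $\|P_\rho W\|_{L^\infty}\le Cr^6\rho^{-2}\le Cr$. We integrate over these $\rho$ and use $I_\rho\ge0$ for the others. This yields
\[
\pi^{-\frac12}r^{-\frac52}\big(\overline Z-\lambda b(r)^2-Cr\big)\le I\le Cr^{-\frac32},
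\]
which is \eqref{Zb}.

\step{3}{Return to a single scale}
The function $q-W$ is an average of the functions $P_sq$ with $s\ge r_*$. For $\rho\le r^A\le r_*^2$ and any time, \eqref{Pw} and \eqref{Zb} give
\[
\|w_\rho\|_{L^\infty}\le2\|W\|_{L^\infty}+\|(1-P_\rho)(q-W)\|_{L^\infty}\le2\overline Z+C\rho^2r_*^{-2}\le2\lambda b(r)^2+Cr.
\]
This is \eqref{rec}. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{darcy}:} By the Appendix, it is enough to prove \eqref{db} for regularized solutions.

\step{1}{A modulus of continuity}
Let $y(r)=b(r)/(8\|q_0\|_{L^\infty})$. Then $y\le1/4$, and $y(r^A)\le y(r)^2+C_2r$ by \eqref{rec}. Put $r_0=1/(16+16C_2)$ and $r_k=r_0^{A^k}$, so that $C_2r_k\le16^{-2^k}$. Induction gives $y(r_k)\le2^{-1-2^k}$. For $r_{k+1}\le r\le r_k$ we have $y(r)\le y(r_k)$ and $\ell(r)\le CA^k$. Since $A^{2k}2^{-2^k}$ is bounded,
\be\label{dini}
b(r)\le C\ell(r)^{-2}\qquad\text{for all }r>0.
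\ee

\step{2}{The field is bounded}
With $\rho_j=2^{j/2}r$ we have $P_{\rho_j}q-P_{\rho_{j+1}}q=P_{\rho_j}w_{\rho_j}$. Summing over $j\ge0$ gives $\|\na P_rq\|_{L^\infty}\le C\sum_j\rho_j^{-1}b(\rho_j)$. By \eqref{dini},
\[
\int_0^1\|\na P_rq\|_{L^\infty}dr\le C\sum_{j\ge0}2^{-\frac j2}\int_0^{2^{j/2}}b(\rho)\frac{d\rho}\rho\le C\sum_{j\ge0}2^{-\frac j2}(1+j)\le C.
\]
For $r\ge1$ we use $\|\na P_rq\|_{L^\infty}\le Cr^{-2}\|q\|_{L^2}$. Thus $\|E\|_{L^\infty}\le C$ by \eqref{sub}. As $\omega=E\cdot\na^\perp q$, \eqref{ell} gives
\be\label{up}
\|\na u\|_{L^p}\le C_p(1+\|\na q\|_{L^p}),\qquad 2\le p<\infty.
\ee

\step{3}{The $H^1$ bound}
We use \eqref{H1}, \eqref{up} with $p=3$, and \eqref{int2} for $w_r$. For $0<r\le1$ we get
\[
\frac12\frac d{dt}\|\na q\|_{L^2}^2+\|\La^{\frac32}q\|_{L^2}^2\le C+C\|\na w_r\|_{L^3}^3+C\|\na P_rq\|_{L^3}^3\le Cb(r)\|\La^{\frac32}q\|_{L^2}^2+Cr^{-3}.
\]
By \eqref{dini} we can fix $r$ with $Cb(r)\le1/2$. Since $\|\na q\|_{L^2}^2\le\|\La^{3/2}q\|_{L^2}^2+\|q\|_{L^2}^2$, it follows that $\|\na q\|_{L^2}\le C$.

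\step{4}{The $C^{1,\beta}$ bound}
Let $J=\sup_t\|\na q\|_{L^\infty}$, $N=\sup_t[\na q]_\beta$ and $p=2/(1-\beta)$. By Step 3, $\|\na q\|_{L^p}\le CJ^\beta$. So \eqref{up} and Lemma \ref{lsch} give $N\le C(1+J^{1+\beta})$. Applying \eqref{int1} to $w_r$, we also have
\[
J\le Cr^{-1}+Cb(r)^{\frac\beta{1+\beta}}N^{\frac1{1+\beta}}.
\]
Hence $N\le Cr^{-1-\beta}+Cb(r)^\beta N$ for $r\le1$. We fix $r$ small by \eqref{dini} and obtain $\|q\|_X\le C$. The bound for $u$ follows from \eqref{RX} and \eqref{ell}. \qed

\section{Long Time Behavior of Solutions}\label{s5}

\begin{thm}\label{decay}
Let $(q,u)$ be a solution given by Theorem \ref{euler} or Theorem \ref{darcy}. If $\Om$ is bounded, then $\|q(t)\|_{W^{1,\infty}}\le Ce^{-ct}$. If $\Om=\R^2$ and $q_0\in L^1$, then for all $t\ge0$
\be\label{d1}
\|q(t)\|_{L^2}\le\frac C{1+t},\qquad \|q(t)\|_{L^\infty}+\|\na q(t)\|_{L^2}\le\frac C{(1+t)^2},\qquad \|\na q(t)\|_{L^\infty}\le\frac C{(1+t)^3},
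\ee
with $C$ independent of $\nu\ge0$. If $\int q_0\,dx\ne0$, each of these four norms has a matching lower bound for large $t$.
\end{thm}

\pf The assertion for bounded domains follows from Lemma \ref{ldec}, \eqref{int1} and the bound on $\|q\|_X$. Let $\Om=\R^2$. Lemma \ref{ldec} gives the bounds on $\|q\|_{L^\infty}$ and, by interpolation with $L^1$, on $\|q\|_{L^2}$. We prove the gradient bounds for regularized solutions; they persist in the limit. About the velocity we use only that $\|u\|_{L^2}$, $\|u\|_{L^\infty}$ and $\|\na u\|_{L^p}$, $2\le p<\infty$, are bounded.

\step{1}{Large scales}
Let $r\ge1$ and $\vt(t)=(T_0+t)^3$, where $T_0=24r+3/c_0$ and $c_0$ is the constant of Lemma \ref{lsch} for $\alpha=\beta$. Put $A_1=\|\na P_rq\|_\vt$ and $A_2=\|w_r\|_\vt$. We decompose
\be\label{nl}
u\cdot\na q=u\cdot\na P_rq+\na\cdot(uw_r).
\ee
The operator $P_r\na\cdot$ has norm $Cr^{-2}$ from $L^2$ to $L^\infty$, so $\|\cC_r\|_\vt\le CA_1+Cr^{-2}A_2$. By \eqref{Pw},
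\[
\|P_{2r}w_r\|_\vt\le r^2\|P_{\sqrt3r}\na\cdot\na P_rq\|_\vt\le CrA_1.
\]
Lemma \ref{lw} with $\rho=2r$ gives
\be\label{A2}
A_2\le CT_0^3+CrA_1+Cr^{-1}A_2.
\ee
Let $S(t)=e^{-t(\La-\epsilon\Delta)}$. The symbol of $P_rS(t)$ is at most $Ce^{-(r+t)|\xi|}$. Hence $\na^jP_rS(t)$ has norm at most $C(r+t)^{-j-2/p}$ from $L^p$ to $L^\infty$, for $p=1,2$. Duhamel's formula on $[t/2,t]$ and \eqref{nl} give
\[
\|\na P_rq(t)\|_{L^\infty}\le\frac{C\|q_0\|_{L^1}}{(r+t)^3}+C\int_{t/2}^t\left(\frac{\|\na P_rq(s)\|_{L^\infty}}{(r+t-s)^2}+\frac{\|w_r(s)\|_{L^\infty}}{(r+t-s)^3}\right)\|u(s)\|_{L^2}\,ds.
\]
As $\vt(t)\le8\vt(s)$ in the integral,
\be\label{A1}
A_1\le CT_0^3+Cr^{-1}A_1+Cr^{-2}A_2.
\ee
By \eqref{A2} and \eqref{A1}, the number $A_3=A_1+r^{-3/2}A_2$ obeys $A_3\le CT_0^3+Cr^{-1/2}A_3$. We fix $r$ large and conclude that $A_1+A_2\le C$.

\step{2}{The gradient in $L^\infty$}
Let $N=\sup_t\vt[\na q]_\beta$. By \eqref{int1} for $w_r$ and Lemma \ref{lsch},
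\[
\|\na q\|_\vt\le A_1+CA_2^{\frac\beta{1+\beta}}N^{\frac1{1+\beta}},\qquad N\le C+C\|\na q\|_\vt.
\]
Thus $\|\na q\|_\vt\le C$, which is the last bound in \eqref{d1}.

\step{3}{The gradient in $L^2$}
Let $y=\|\na q\|_{L^2}$. The right side of \eqref{H1} is at most $\|\na u\|_{L^2}\|\na q\|_{L^\infty}y$, and $y^3\le\|q\|_{L^2}\|\La^{3/2}q\|_{L^2}^2$. Therefore
\[
y'+c(1+t)y^2\le C(1+t)^{-3}.
\]
For $K$ large, $K(1+t)^{-2}$ is a supersolution, and so $y\le K(1+t)^{-2}$.

\step{4}{Sharpness}
Now let $\epsilon=0$ and $t\ge2$. By Duhamel's formula and \eqref{d1},
\[
\|q(t)-e^{-t\La}q_0\|_{L^2}\le\frac C{t^2}\int_0^{t/2}\|uq\|_{L^1}ds+\int_{t/2}^t\|u\|_{L^2}\|\na q\|_{L^\infty}ds\le\frac{C\log t}{t^2}.
\]
By Plancherel's theorem, $t\|e^{-t\La}q_0\|_{L^2}\to c|\int q_0\,dx|$. If this limit is positive, then $\|q\|_{L^2}\ge c/t$ for large $t$. The other lower bounds follow from $\|q\|_{L^1}\le\|q_0\|_{L^1}$ and the inequalities
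\[
\|q\|_{L^2}^2\le\|q\|_{L^1}\|q\|_{L^\infty},\qquad \|q\|_{L^2}^2\le C\|q\|_{L^1}\|\na q\|_{L^2},\qquad \|q\|_{L^\infty}^3\le C\|q\|_{L^1}\|\na q\|_{L^\infty}^2.
\]
The theorem is proved. \qed

\medskip
An ideal fluid, unlike the viscous fluid of \cite{AI2}, need not come to rest.

\begin{cor}
Let $\kappa=1$ and $\gamma=\nu=0$, and let $\Psi_t$ be the flow map of $u$. If $\Om=\R^2$ and $q_0\in L^1$, there are a bounded continuous function $\omega_\infty$ and a number $e_\infty\ge\|u_0\|_{L^2}-C_*\|q_0\|_{L^2}^2$, with $C_*$ universal, such that
\[
\|\omega(t)\circ\Psi_t-\omega_\infty\|_{L^\infty}\le C(1+t)^{-4},\qquad \big|\|u(t)\|_{L^2}-e_\infty\big|\le C(1+t)^{-2}.
\]
If $\Om$ is bounded, $\omega(t)\circ\Psi_t$ and $\|u(t)\|_{L^2}$ converge exponentially fast.
\end{cor}

\pf We have $\pa_t(\omega\circ\Psi_t)=(E\cdot\na^\perp q)\circ\Psi_t$ and $|\frac d{dt}\|u\|_{L^2}|\le\|qE\|_{L^2}$. In a bounded domain both right sides decay exponentially. In $\R^2$, \eqref{sub} and \eqref{d1} give
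\[
\|E\|_{L^\infty}\le C\int_0^\infty\min\{\|\na q\|_{L^\infty},\,r^{-3}\|q\|_{L^1}\}\,dr\le C(1+t)^{-2},
\]
so the right sides are $O((1+t)^{-5})$ and $O((1+t)^{-3})$. Finally, $\int_0^\infty\|qE\|_{L^2}dt\le C_*\|q_0\|_{L^2}^2$ by the argument for \eqref{energy}. \qed

\begin{thm}\label{limit}
Let $\gamma=1$, $\nu=0$, $q_0\in X\cap L^1$ and $u_0\in Y$. Let $(q^\kappa,u^\kappa)$ and $(q,u)$ be the solutions given by Theorems \ref{euler} and \ref{darcy}. There are $\kappa_0>0$ and $C$, independent of $\kappa$, such that for $0<\kappa\le\kappa_0$ and all $t\ge0$,
\[
\|q^\kappa(t)-q(t)\|_{L^2}\le C\kappa,\qquad \|u^\kappa(t)-u(t)\|_{L^2}\le C\big(\kappa+e^{-t/(2\kappa)}\big).
\]
\end{thm}

\pf In this proof the constants do not depend on $\kappa$. Let $\zeta=q^\kappa-q$ and $v=u^\kappa-u$. The difference of the forces is $F=\zeta E-\mu q^\kappa R\zeta$, and
\be\label{dF}
\|F\|_{L^2}\le\big(\|E\|_{L^\infty}+\|q^\kappa\|_{L^\infty}\big)\|\zeta\|_{L^2}\le C\|\zeta\|_{L^2}.
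\ee
By \eqref{db}, $\pa_tq$ is bounded in $L^2$. Hence so are $\pa_tu=\PP(E\,\pa_tq-\mu qR\pa_tq)$ and $u\cdot\na u$. We have
\[
\kappa(\pa_tv+u^\kappa\cdot\na v+v\cdot\na u)+v+\na(\Pi^\kappa-\Pi)=F-\kappa(\pa_tu+u\cdot\na u).
\]
If $\kappa\sup_t\|\na u\|_{L^\infty}\le1/2$, then $\kappa\frac d{dt}\|v\|_{L^2}+\frac12\|v\|_{L^2}\le C\|\zeta\|_{L^2}+C\kappa$. With $\eta(t)=\sup_{s\le t}\|\zeta(s)\|_{L^2}$ it follows that
\[
\|v(t)\|_{L^2}\le C\big(e^{-t/(2\kappa)}+\kappa+\eta(t)\big).
\]
The equation $\pa_t\zeta+u^\kappa\cdot\na\zeta+\La\zeta=-v\cdot\na q$ gives $\eta(t)\le\int_0^t\|\na q\|_{L^\infty}\|v\|_{L^2}ds$. By Theorem \ref{decay}, $\|\na q\|_{L^\infty}$ is bounded and integrable on $(0,\infty)$. Thus $\eta(t)\le C\kappa+C\int_0^t\|\na q\|_{L^\infty}\eta\,ds$, and Gronwall's inequality gives $\eta\le C\kappa$. \qed

\section{Appendix: Existence and Uniqueness of Solutions}

Here we construct the regularized solutions and deduce Theorems \ref{euler} and \ref{darcy} from the a priori bounds \eqref{eb} and \eqref{db}.

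\step{1}{Local existence for fixed $\epsilon$}
Let $T\le1$ and $M=1+\sup_{s\ge0}\|e^{s\Delta}q_0\|_X$. The set
\[
\mathcal B=\Big\{q\in C([0,T];H^1_0):\ \sup_t\|q(t)\|_X\le M\Big\}
\]
is closed in $C([0,T];H^1_0)$. For $q\in\mathcal B$, the force $\PP(qE)$ is continuous in $L^2$, and it is bounded in $Y$ by \eqref{RX} and \eqref{ell}. Let $u[q]$ be the solution of \eqref{eq2} with this force. In the Darcy case $u[q]=\PP(qE)$. In the inertial case it is given by the classical global theory of the forced planar Euler and Navier--Stokes equations in H\"older spaces \cite{BCD,K,MB}, which is not affected by the term $\gamma u$. In both cases $u[q]$ is continuous in $L^2$, and bounded in $Y$ uniformly on $\mathcal B$. The force is Lipschitz in $q$ for the $L^2$ norm, as in \eqref{dF}. So the energy estimate shows that $q\mapsto u[q]$ is Lipschitz on $\mathcal B$ for the norm of $C([0,T];L^2)$.

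Put $f[q]=u[q]\cdot\na q+\La q$ and
\[
\mathcal F(q)(t)=e^{\epsilon t\Delta}q_0-\int_0^te^{\epsilon(t-s)\Delta}f[q](s)\,ds.
\]
On $\mathcal B$, the map $f$ is bounded in $L^2\cap C^\beta$, and it is Lipschitz from $C([0,T];H_0^1)$ to $C([0,T];L^2)$. By \eqref{gauss}, for $s\le1$,
\[
\|e^{s\Delta}f\|_X\le Cs^{-\frac{1+\beta}2}\big(\|f\|_{L^2}+\|f\|_{L^\infty}\big),\qquad \|e^{s\Delta}f\|_{H^1}\le Cs^{-\frac12}\|f\|_{L^2}.
\]
Both singularities are integrable. Hence $\mathcal F$ is a contraction of $\mathcal B$ if $T$ is small in terms of the parameters, $\|q_0\|_X$ and, in the inertial case, $\|u_0\|_Y$.

The fixed point solves $\pa_tq-\epsilon\Delta q=-f[q]$. Maximal $L^2$ regularity gives $q\in L^2(0,T;H^2)\cap H^1(0,T;L^2)$. By interpolation, $q$ and $f[q]$ are continuous in time with values in $L^\infty$. Since $f[q]$ is also bounded in $C^\beta$, interior regularity for the heat equation shows that $\pa_tq$ and $\na^2q$ are continuous in $\Om\times(0,T]$. These are the properties used in section \ref{s2}.

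\step{2}{Global existence and the limit $\epsilon\to0$}
The bounds \eqref{eb} and \eqref{db} were proved on every interval of existence, with constants independent of $\epsilon$. By Step 1 the regularized solutions are global.

Consider two solutions $(q_i,u_i)$ with the same data and with parameters $\epsilon_i,\nu_i\ge0$. Let $\zeta=q_1-q_2$ and $v=u_1-u_2$. Below, $C_T$ depends on the norms of these solutions in $L^\infty(0,T;X\times Y)$. Integrating the terms with $\epsilon_i$ by parts, we get
\[
\frac d{dt}\|\zeta\|_{L^2}^2\le2\|\na q_2\|_{L^\infty}\|v\|_{L^2}\|\zeta\|_{L^2}+C_T(\epsilon_1+\epsilon_2).
\]
In the Darcy case $\|v\|_{L^2}\le C_T\|\zeta\|_{L^2}$, as in \eqref{dF}. In the inertial case we write $\nu_1\Delta u_1-\nu_2\Delta u_2=\nu_1\Delta v+(\nu_1-\nu_2)\Delta u_2$ and obtain
\[
\frac d{dt}\|v\|_{L^2}^2\le2\|\na u_2\|_{L^\infty}\|v\|_{L^2}^2+C_T\|\zeta\|_{L^2}\|v\|_{L^2}+C_T|\nu_1-\nu_2|.
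\]
Gronwall's inequality gives, in both cases,
\be\label{stab}
\sup_{t\le T}\big(\|\zeta\|_{L^2}^2+\|v\|_{L^2}^2\big)\le C_T\big(\epsilon_1+\epsilon_2+|\nu_1-\nu_2|\big).
\ee
For fixed $\nu$, the regularized solutions therefore converge in $C([0,T];L^2)$ as $\epsilon\to0$. By interpolation they converge in $C([0,T];C^1(\overline\Om))$. The limit is a classical solution, and it inherits all the bounds by lower semicontinuity.

\step{3}{Uniqueness and the inviscid limit}
Estimate \eqref{stab} with $\epsilon_1=\epsilon_2=0$ and $\nu_1=\nu_2$ gives uniqueness of classical solutions. With $\nu_1=\nu$ and $\nu_2=0$ it gives the rate $O(\sqrt\nu)$ in Theorem \ref{euler}, because \eqref{eb} is uniform in $\nu$. \qed

\end{document}
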